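\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathsf M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Towers of exponentials in semiclassical resolvent estimates for many-body Schr\"odinger operators.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a semiclassical Schr\"odinger operator with a smooth decaying potential, the weighted resolvent at positive energy is bounded by $e^{C/h}$, whatever the classical dynamics. We determine what replaces this bound for many-body operators. For $n$ particles moving among fixed centres, the resolvent is bounded by a tower of $n$ exponentials of $C/h$. If Coulomb singularities are present, the same holds with a power of $1/h$ at the top. This covers all molecules with clamped nuclei. The height of the tower is optimal: for each $n\ge2$ and each function $\varepsilon(h)\to0$, we construct smooth short-range potentials, with many-body forces, for which the resolvent exceeds a tower of $n$ exponentials of $\varepsilon(h)/h$ along a sequence of values of $h$. In particular, the exponential bound fails for three-body operators.

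\medskip\noindent
{\bf Keywords:} many-body Schr\"odinger operators, Coulomb singularities, semiclassical resolvent estimates, trapping, Mourre estimate, quasimodes.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction.}

Semiclassical scattering theory rests on bounds for the resolvent on the continuous spectrum. The operators which describe molecules present two difficulties. Their potentials have Coulomb singularities, and, as there are several particles, they do not decay in all directions.

Castella, Jecko and Knauf \cite{cjk} dealt with the first difficulty. For one particle in $\R^3$, they proved that the resolvent is $O(1/h)$ exactly when the regularized classical flow is non-trapping. They also showed that two attractive nuclei force trapping at every positive regular value of the potential \cite[Corollary 5.2]{cjk}. For molecules, one is therefore led to ask how large the resolvent can be when nothing is assumed on the flow.

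For one particle in a smooth potential, the answer is $e^{C/h}$, by a theorem of Burq. We answer the question for the class of many-body operators. Each additional particle costs one more exponential, and this loss really occurs.

\subsection{The many-body operators.}

We use the usual geometric framework (see \cite{dg}). Let $X$ be a Euclidean space. Let $(X^a)$ be a finite family of subspaces, stable under sums and containing $\{0\}$ and $X$. We write $x^a$ for the orthogonal projection of $x$ on $X^a$. The \emph{height} $n$ is the greatest length of a chain
\[\{0\}\subsetneq X^{a_1}\subsetneq\dots\subsetneq X^{a_n}=X .\]
It equals $n$ for $n$ particles in an external field, and $N-1$ for $N$ interacting particles in their centre of mass frame.

For $h\in\,]0;1]$, let
\[P=-h^2\Delta+V,\qquad V(x)=\sum_{X^a\ne\{0\}}V_a(x^a).\]
Each $V_a$ is real and is the sum of two parts. The first one, $V_a^\infty$, is smooth and satisfies, for some $\rho>0$ and all multi-indices $\nu$,
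\begin{equation}\label{decay}
|\partial^\nu V_a^\infty(y)|\le C_\nu\br y^{-\rho-|\nu|},\qquad \br y=(1+|y|^2)^{1/2}.
\end{equation}
The second one is a finite sum of \emph{Coulomb terms} $f_j(y)/|y-s_j|$, with $f_j\in C_0^\infty(X^a)$ and $s_j\in X^a$. These may have either sign, and are allowed only if $\dim X^a\ge3$. The operator $P$ is self-adjoint on $H^2(X)$.

The \emph{subsystem} $a$ is the operator of the same type on $X^a$, built from the $V_b$ with $X^b\subset X^a$. It is \emph{proper} if $X^a\ne X$, and its height is then at most $n-1$.

\subsection{Main notation.}

For a compact set $I\subset\,]0;+\infty[$ and $s>1/2$, we study
\[\cN_s(I;h)=\sup_{\Re z\in I,\ \Im z\ne0}\ \big\|\br x^{-s}(P-z)^{-1}\br x^{-s}\big\| .\]
We set $\exp_1=\exp$ and $\exp_{k+1}=\exp\circ\exp_k$. The scalar product is linear on the right, $\br T_u=\br{u,Tu}$, and $E_+=\max(E,0)$. The letters $c,C$ stand for positive constants independent of $h$.

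Let $\Gamma=1$ if there are no Coulomb terms, and $\Gamma=1/h$ otherwise. A positive quantity is \emph{moderate} if it is at most $C\Gamma^C$. The letter $\M$ denotes a moderate quantity, which may change from line to line. For smooth potentials it is just a constant.

\subsection{Earlier results.}

For fixed $h$, the finiteness of $\cN_s(I;h)$ follows from the works of Mourre \cite{mo}, Perry, Sigal and Simon \cite{pss}, and Froese and Herbst \cite{fh1,fh2}. Their proofs use compactness and do not give a bound. For smooth potentials, and under non-trapping assumptions on the system and its subsystems, G\'erard \cite{ge} (three bodies) and Wang \cite{wa} ($N$ bodies) proved that $\cN_s=O(1/h)$.

Without dynamical assumptions, much is known when $n=1$. The bound $e^{C/h}$ is due to Burq \cite{bu1,bu2}. See also Cardoso and Vodev \cite{cv}, and Datchev \cite{da} for the weighted form used here. It is optimal \cite{ddz}. Even for merely bounded, compactly supported potentials, one has a single exponential of a power of $1/h$ \cite{kv,sh}. For $n\ge2$, we know of no earlier bound of any size which holds without a dynamical assumption.

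\subsection{Survey.}

\begin{theorem}\label{upper}
Let $P$ have height $n\ge1$, let $I\subset\,]0;+\infty[$ be compact, and let $s>1/2$. There is $C>0$ such that, for all $h\in\,]0;1]$,
\[\cN_s(I;h)\le\exp_n(Ch^{-C}).\]
If there are no Coulomb terms, then $\cN_s(I;h)\le\exp_n(C/h)$.
\end{theorem}

For $n=1$ and a smooth potential, this is Burq's bound. The next result shows that none of the $n$ exponentials can be removed.

\begin{theorem}\label{lower}
Let $n\ge2$, $0<\rho<2$, and let $\varepsilon(h)>0$ tend to $0$ with $h$. There are smooth functions $V_k\ge0$ on $\R^{3k}$ satisfying \eqref{decay}, and a sequence $h_j\to0$, such that the operator
\[P=-h^2\Delta+V_1(x_1)+V_2(x_1,x_2)+\dots+V_n(x_1,\dots,x_n)\]
on $\R^{3n}$, which has height $n$, satisfies
\[\cN_s(\{1\};h_j)\ge\exp_n\big(\varepsilon(h_j)/h_j\big)\]
for every $s>1/2$ and all large $j$.
\end{theorem}

The potentials may thus be short-range. For $n=2$, which is a three-body problem with one infinite mass, the growth is doubly exponential. The examples use many-body forces. We do not claim that the tower is attained by pair potentials (see Section \ref{molecules}).

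Here is the mechanism. Suppose that a cluster has a quasimode of accuracy $\delta$, and place another particle at a distance $r=\delta^{-o(1)}$. Condition \eqref{decay} allows there an oscillating interaction which is much larger than $\delta$. We use it to pass all the energy of the cluster to the new particle. The cluster is left with a slightly negative energy, so the wave it would have radiated becomes evanescent. The result is a quasimode of accuracy $\exp(-r^c)$, and the procedure can be repeated. The idea of switching between two solutions where one dominates the other, and of recovering the potential by division, goes back to Meshkov \cite{me}. Here the potential must in addition be real, independent of $h$, and a symbol.

The proof of Theorem \ref{upper} makes the arguments of \cite{fh1,fh2,mo} effective. Compactness is replaced by a Carleman estimate whose weight flattens out at large distances, as in \cite{da}. The singularities are controlled by the smoothing estimate of Kato and Yajima \cite{ky}, so that no regularization of collisions is needed.

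Section \ref{prelim} contains the tools common to both proofs. Theorem \ref{lower} is proved in Section \ref{sec-lower} and Theorem \ref{upper} in Section \ref{sec-upper}. Section \ref{molecules} deals with molecules.

\section{Preliminaries.}\label{prelim}

Let $p=-ih\nabla$, $\|u\|_1^2=\|u\|^2+\|pu\|^2$, and
\[A=\tfrac12(x\cdot p+p\cdot x),\qquad B=\tfrac ih[P,A]=2p^2-x\cdot\nabla V .\]

\subsection{Control of the singularities.}

Let $\Sigma(u)$ be the sum of the norms $\||x^a-s_j|^{-1}u\|$ over all Coulomb terms. For $|x_0|\le10$,
\begin{equation}\label{pot}
\|Vu\|\le C(\|u\|+\Sigma(u)),\qquad |\br{(x-x_0)\cdot\nabla V}_u|\le C(\|u\|+\Sigma(u))^2 .
\end{equation}
Hardy's inequality gives $\Sigma(u)\le C\Gamma\|u\|_1$. Hence $B$ is a bounded form on $H^1$. Also, if a real function $\mu$ has a moderate upper bound, then
\begin{equation}\label{H1}
\|u\|_1^2\le\M\|u\|^2+2\br{P-\mu}_u\le\M\|u\|^2+\|(P-\mu)u\|^2 .
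\end{equation}
At high energy we need more than Hardy's inequality.

\begin{lemma}\label{kato}
For all $\mu\in\R$ and $u\in H^2$,
\[\Sigma(u)^2\le C\Gamma^4\|u\|^2+C\Gamma^2\|u\|\,\|(P-\mu)u\| .\]
\end{lemma}

\begin{proof}
In dimension at least $3$, the operator $|y|^{-1}(-\Delta-z)^{-1}|y|^{-1}$ is bounded uniformly in $z\in\C\setminus\R$ \cite{ky}. Taking imaginary parts, we get $\||y|^{-1}(-\Delta-\lambda-i\eta)^{-1}\|\le C\eta^{-1/2}$ for $\lambda\in\R$ and $\eta>0$. Optimizing in $\eta$ gives
\[\||y|^{-1}w\|^2\le C\|w\|\,\|(-\Delta-\lambda)w\| .\]
We apply this on $X^a$, after a Fourier transform in the other variables. By the Cauchy--Schwarz inequality and \eqref{pot},
\[\Sigma(u)^2\le C\Gamma^2\|u\|\,\|(p^2-\mu)u\|\le C\Gamma^2\|u\|\big(\|(P-\mu)u\|+\|u\|+\Sigma(u)\big).\]
The last term is absorbed.
\end{proof}

\subsection{Weighted identities.}

We recall a computation from \cite{fh2}. Let $E\in\R$ and let $u\in H^2$ have compact support. Let $F$ be radial and smooth near $\supp u$, and write $\nabla F=\gamma x$. We set
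\[v=e^{F/h}u,\qquad f=e^{F/h}(P-E)u,\qquad \mu=E+|\nabla F|^2,\]
and $\|u\|_F=\|e^{F/h}u\|+\|e^{F/h}pu\|$. A dot denotes the action of $x\cdot\nabla$. Since $e^{F/h}pe^{-F/h}=p+i\nabla F$,
\begin{equation}\label{conj}
f=(P-\mu)v+i(\gamma A+A\gamma)v,\qquad \gamma A+A\gamma=2\gamma A-ih\dot\gamma .
\end{equation}
Pairing with $v$ and with $Av$, we obtain
\begin{align}
\br{P-\mu}_v&=\Re\br{v,f},\label{energy}\\
\br{B+\dot\mu-h\ddot\gamma}_v+\frac4h\int\gamma|Av|^2&=\frac2h\Im\br{Av,f}\le\frac Ch\|v\|_1\|\br xf\| .\label{virial}
\end{align}
These identities are checked for $u\in C_0^\infty$ and extend by density.

\subsection{A Carleman estimate with linear weight.}

\begin{lemma}\label{linear}
There is a moderate $\alpha\ge1$ such that, for all $E\ge0$ and all compactly supported $u\in H^2$,
\[\|u\|_{\alpha|x|}\le e^{\M/h}\,\big\|\br xe^{\alpha|x|/h}(P-E)u\big\| .\]
\end{lemma}

\begin{proof}
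Assume first that $u=0$ for $|x|\le1$, and take $F=\alpha|x|$. Then $\mu=E+\alpha^2$ is constant, and $\ddot\gamma=-\dot\gamma=\gamma\le\alpha$ on $\supp u$. Let
\[\cQ^2=\|pv\|^2+\alpha^2\|v\|^2+h^{-1}\|\gamma^{1/2}Av\|^2 .\]
By \eqref{energy}, $\alpha^2\|v\|^2\le\|pv\|^2+\br V_v+\|v\|\|f\|$. With \eqref{virial} and \eqref{pot}, this gives
\[\cQ^2\le Ch^{-1}\cQ\,\|\br xf\|+C\alpha\|v\|^2+C\Sigma(v)^2 .\]
By \eqref{conj}, $\|(P-\mu)v\|\le\|f\|+3\alpha^{1/2}\cQ$. Lemma \ref{kato} then yields
\[\Sigma(v)^2\le C(\Gamma^4\alpha^{-2}+\Gamma^2\alpha^{-1/2})\cQ^2+C\Gamma^2\alpha^{-1}\cQ\|f\| .\]
For $\alpha=C_1\Gamma^4$ with $C_1$ large, we conclude that $\|u\|_F\le C\cQ\le Ch^{-1}\|\br xf\|$.

By \eqref{pot}, the same proof works with the origin moved to a point $x_0$ with $|x_0|=10$. For a general $u$, apply each of the two estimates to $u$ multiplied by a cutoff which vanishes within distance $1$ of the centre and equals $1$ beyond distance $2$. The commutator with this cutoff lives where the weight is at most $e^{2\alpha/h}$. There the other cutoff equals $1$ and the other weight is at least $e^{8\alpha/h}$. For $C_1$ large, both commutators are absorbed when the estimates are added. Finally, the two weights differ by a factor at most $e^{10\alpha/h}$.
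\end{proof}

For smooth potentials, the constants depend only on those in \eqref{decay} with $|\nu|\le1$. The Hahn--Banach theorem gives the following consequence.

\begin{corollary}\label{solve}
Assume that there are no Coulomb terms. Let $E\ge0$ and $r\ge1$. For each real $G\in L^2(\{|x|<r\})$, the equation $(P-E)w=G$ has a real solution in this ball with $\|w\|\le e^{Cr/h}\|G\|$.
\end{corollary}

\section{Necessity of the tower.}\label{sec-lower}

We prove Theorem \ref{lower}. Fix $\chi\in C^\infty(\R;[0;1])$, equal to $1$ on $]-\infty;1]$ and to $0$ on $[2;+\infty[$. We write $g\prec m$ on a set if $|(h\partial)^\nu g|\le C_\nu m$ there, for all $\nu$. We denote balls by $B(y,\varrho)$.

We often use interior elliptic estimates on balls of radius $h$. If $q\prec1$, if $|g|\le Cm$ and $(-h^2\Delta+q)g\prec m$ on such a ball, and if $m$ varies there by a bounded factor, then $g\prec m$ at the centre.

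\subsection{Two lemmas.}

\begin{lemma}\label{harnack}
There is $C_0$, depending only on $n$, with the following property in every dimension at most $3n$. If $\Phi>0$ and $|h^2\Delta\Phi|\le q_0^2\Phi$ on $B(y,\varrho)$, then
\[|\nabla\log\Phi(y)|\le C_0\,(q_0/h+1/\varrho).\]
\end{lemma}

\begin{proof}
Rescale the ball of radius $\min(\varrho,h/q_0)$ to the unit ball. Then use Harnack's inequality and the interior gradient estimate.
\end{proof}

The second lemma absorbs an error into a real potential, even where the function changes sign.

\begin{lemma}\label{correct}
Let $\cL=-h^2\Delta+q$ with $q\prec1$ real. Let $u,\cE_0$ be real and smooth, with $\cE_0$ compactly supported. Assume that, for some positive function $m$ and some $\eta=o(1)$,
\[|u|+h|\nabla u|\ge cm,\qquad u\prec m,\qquad \cE_0\prec\eta m\qquad\text{on }\supp\cE_0 .\]
Then, for small $h$, there are real smooth functions $W$ and $\tilde u$ such that
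\[(\cL+W)\tilde u=\cL u-\cE_0 .\]
Both $W$ and $\tilde u-u$ are supported in $\supp\cE_0$, with $W\prec\eta$ and $\tilde u-u\prec\eta m$.
\end{lemma}

\begin{proof}
Let $b=\frac12\cE_0/(u^2+h^2|\nabla u|^2)$, extended by $0$. It is smooth and $b\prec\eta/m$. We have $\cL(bu^2)=-2h^2b|\nabla u|^2+uG$, where
\[G=qbu-h^2(u\Delta b+4\nabla b\cdot\nabla u+2b\Delta u)\prec\eta .\]
Thus $\tilde u=u(1+bu)$ satisfies $\cL\tilde u=\cL u-\cE_0+u(2bu+G)$. Take $W=-(2bu+G)/(1+bu)$.
\end{proof}

\subsection{The induction hypothesis and the first particle.}

The potential $V_1$ is chosen once and for all. The others are built in stages, one for each $h_j$. We describe one stage. The earlier stages have produced nonnegative functions $V_k^0\in C_0^\infty(\R^{3k})$, $2\le k\le n$. Constants may depend on them, except for the numbers $R,\tau,\theta$ chosen below.

Let $\sigma=1-\rho/2\in\,]0;1[$. Choose $\varepsilon_\ell\to0$ such that $\varepsilon_\ell\ge\ell^{-1/2}$ and $\sigma\varepsilon_\ell\ge12\sup_{h\le1/\ell}\varepsilon(h)$ for large integers $\ell$. We let $\ell\to\infty$ and set
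\[r_2=e^{\varepsilon_\ell\ell},\qquad r_{k+1}=\exp(r_k^{\sigma/2}),\qquad \omega_k=r_k^{\sigma-2},\qquad E_k=h\Big(2\ell+3+4\sum_{i=2}^k\omega_i\Big).\]
We define $h$ by $E_n=1$. Thus $h\ell\to1/2$ and $E_k\to1$. Let $L_1\ge R+2$ be a constant such that all $V_k^0$ are supported in balls $B(0,L_1)$, and let
\[\delta_1=e^{-R^2/(6h)},\qquad L_k=3r_k,\qquad \delta_k=e^{-r_k^\sigma/(400h)}\quad(k\ge2).\]
For all $k\ge1$, these choices give
\begin{equation}\label{scales}
h^{-1}+L_k+\log(1/\delta_k)=r_{k+1}^{o(1)},\qquad \delta_k=O(r_{k+1}^{-N})\ \text{ for all }N .
\end{equation}

For $k=1,\dots,n$ we construct $P_k=-h^2\Delta+U_k$ and a real smooth function $\psi_k$ of $y=(x_1,\dots,x_k)$, with the following properties for large $\ell$ and some $c\in\,]0;1[$.
\begin{enumerate}
\item[(a)] $U_k\ge0$ is a smooth many-body potential satisfying \eqref{decay} uniformly in $\ell$. It vanishes for $|x_1|\ge L_k$.
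\item[(b)] $\psi_k\prec1$, and $\psi_k$ is supported in $\{|y|\le L_k\}$. Also $\psi_k\ge c$ on $B(y_k,ch)$, for a point $y_k$ at which $|x_1|\le1$.
\item[(c)] $(P_k-E_k)\psi_k$ is supported in a compact set $Z_k\subset\{|y|\le L_k\}$, at distance at least $c$ from $y_k$. On $Z_k$ we have $\psi_k\prec\delta_k^2$.
\item[(d)] Let $f_k=\chi(2|y-y_k|/(ch))$, $\kappa_k=h/L_k$ and $\Phi_k=(P_k+\kappa_k^2)^{-1}f_k$. Then $\Phi_k\ge\delta_k$ on $Z_k$.
\end{enumerate}
Comparison with constant potentials shows that $0<\Phi_k\le\kappa_k^{-2}$, and that $\Phi_k\ge c'>0$ on $B(y_k,2h)$. Hence $|h^2\Delta\Phi_k|\le C\Phi_k$, and Lemma \ref{harnack} gives
\begin{equation}\label{loglip}
|\nabla\log\Phi_k|\le C/h\quad\text{everywhere}.
\end{equation}

\medskip\noindent{\bf The case $k=1$.}
Write $x_1=(\zeta,\zeta_3)\in\C\times\R$ and $a=(h\ell)^{1/2}$. Set
\begin{align*}
U_1=V_1&=|x_1|^2\,\chi(|x_1|-R)\,\big(1-\chi(|\zeta|/\tau)\big),\\
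\psi_1&=a^{-\ell}\,\Re(\zeta^\ell)\,e^{(a^2-|x_1|^2)/(2h)}\,\chi(|x_1|-R+1).
\end{align*}
This is a harmonic well pierced along an axis. The function $\Phi_1$ gets out through the hole, while $\psi_1$ is kept away from it by its angular momentum.

Without its cutoff, $\psi_1$ is an eigenfunction of $-h^2\Delta+|x_1|^2$ with eigenvalue $E_1$. It takes its maximum $1$ at $y_1=(a,0)$. Properties (a) and (b) are clear. Let
\[Z_1=\{R\le|x_1|\le R+1\}\cup\{|\zeta|\le2\tau,\ |x_1|\le R+1\}.\]
On the first set, $\psi_1\prec e^{-R^2/(3h)}$ if $R$ is large. On the second one, $\psi_1\prec(3\tau)^\ell e^{1/(4h)}\le e^{-R^2/(3h)}$ if $\tau$ is then taken small. This is (c).

For (d), join $y_1$ to a point of $Z_1$ by a path made of a segment to the origin, a part of the axis $\zeta=0$, possibly an arc of the sphere $|x_1|=R+3$, and a final segment of length at most $3$. We only use the path after it last leaves $B(y_1,2h)$. By Lemma \ref{harnack}, $|\nabla\log\Phi_1|$ is $O(1)$ on the axis and the sphere, and at most $C_0(R+4)/h$ on the two segments. Thus $\log\Phi_1\ge-4C_0(R+4)/h-O(1)$ on $Z_1$. This gives (d) if $R$ is large in terms of $C_0$.

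\subsection{Adding a particle.}\label{step}

Assume (a)--(d) for some $k<n$. We drop the index $k$ from $P,U,\psi,E,L,\delta,Z,f,\kappa,\Phi$, and write $r=r_{k+1}$, $\omega=\omega_{k+1}$. The new variable is written $x_{k+1}=(r,0,0)+t$. For a small constant $\theta>0$, let
\[Q=(\omega^2|t|^2+h\omega)\,\chi(4|t|/r)\,\chi(|y|/(\theta r)),\qquad \cL=-h^2\Delta_{y,t}+U+Q-E_{k+1}.\]
We have $0\le Q\le r^{-\rho}/2$ and $|\partial^\nu Q|\le C_\nu r^{-\rho-|\nu|}$, with constants depending only on $\nu$ and $\theta$. We work in the box $\Omega=\{|t|<r/4,\ |y|<\theta r\}$, where both cutoffs equal $1$. With $\varphi(t)=e^{-\omega|t|^2/(2h)}$, we have there
\begin{equation}\label{first}
\cL(\psi\varphi)=\varphi\,(P-E)\psi,\qquad \varphi\ge e^{-r^\sigma/h},\qquad h|\nabla\varphi|\le\omega r\varphi=o(\varphi).
\end{equation}

\medskip\noindent{\bf Step 1: an evanescent wave.}
Let $T=\kappa^2/(16h\omega)$. For $0\le s\le T$, set
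\[\xi_s=(E+\kappa^2)^{1/2}e^{-2h\omega s},\qquad w_s=\exp\Big(-\int_0^s(\xi_{s'}^2-E)\,ds'\Big),\]
\[G_s=w_s\,\varphi(t)\cos(\xi_st_1/h)\,(e^{-sP}f)(y).\]
Then $\kappa^2/2\le\xi_s^2-E\le\kappa^2$, so $w_s\le e^{-\kappa^2s/2}$. Since $e^{-sP}$ is a contraction on $L^\infty$ which commutes with $P$, elliptic estimates give $e^{-sP}f\prec1$. The identity
\[(-h^2\Delta_t+\omega^2|t|^2-3h\omega)\big(\varphi e^{i\xi t_1/h}\big)=(\xi^2+2i\omega\xi t_1)\,\varphi e^{i\xi t_1/h}\]
shows that $\partial_sG_s=-\cL G_s$ in $\Omega$. Hence $\cL\int_0^TG_s\,ds=G_0-G_T$ there.

We have $G_T\prec\exp(-\kappa^4r^{2-\sigma}/(32h))$ on $B(0,3r)$, where $2-\sigma>1$ and $\kappa=r^{-o(1)}$. Corollary \ref{solve} and elliptic estimates give a real solution of $\cL v'=G_T$ in this ball with $v'\prec e^{-r/h}$ on $\Omega$. Thus
\[v=\int_0^TG_s\,ds+v'\qquad\text{satisfies}\qquad \cL v=G_0\ \text{ in }\Omega .\]

Since $U\ge0$, the integral is bounded in modulus by $\varphi\,(-h^2\Delta_y+\kappa^2/2)^{-1}f$. We compare the last factor with the supersolutions $8\kappa^{-2}e^{-\vartheta\cdot(y-y_k)/(2L)}$, $|\vartheta|=1$. With elliptic estimates, we get
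\begin{equation}\label{vsize}
v\prec\kappa^{-2}\varphi\,e^{-|y-y_k|/(2L)}+e^{-r/h}\qquad\text{on }\ \Omega'=\{|t|\le r/5,\ |y|\le\theta r/2\}.
\end{equation}

We claim that, for $|t|<r/4$ and $y$ within distance $h$ of $Z$,
\begin{equation}\label{vshape}
v=\varphi\Phi\,\big(\cos(\xi_0t_1/h)+o(1)\big),\qquad h\partial_{t_1}v=-\varphi\Phi\,\big(\xi_0\sin(\xi_0t_1/h)+o(1)\big).
\end{equation}
At such points $\Phi\ge c\delta$, by (d) and \eqref{loglip}. So $v'$ is negligible, by \eqref{scales} and \eqref{first}. Let $S=6\kappa^{-2}\log(1/\delta)$. Then $S=r^{o(1)}\le T$. Recall that
\[\Phi=\int_0^\infty e^{-\kappa^2s}e^{-sP}f\,ds,\]
with a nonnegative integrand. The range $s\ge S$ contributes $O(\kappa^{-2}\delta^3)=o(\Phi)$ to each of $\Phi$, $v/\varphi$ and $h\partial_{t_1}v/\varphi$. For $s\le S$,
\[w_se^{\kappa^2s}=1+O(h\omega S^2)=1+o(1),\qquad |\xi_s-\xi_0|\,r/h=O(\omega Sr)=o(1).\]
This proves \eqref{vshape}. As $\cL v=0$ at these points, we also get $v\prec\varphi\Phi$ for $y\in Z$ and $|t|\le r/5$.

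\medskip\noindent{\bf Step 2: the interaction.}
Let $u=\psi\varphi+\delta^{1/2}v$. In $\Omega$,
\[\cL u=\cE:=\varphi\,(P-E)\psi+\delta^{1/2}G_0 .\]
We apply Lemma \ref{correct} to $\cE_0=\chi(10|t|/r)\cE$, with $\eta=\delta^{1/2}$. The support of $\cE_0$ has two disjoint parts.
\begin{itemize}
\item For $y\in\supp f$, take $m=\varphi$. By (b), \eqref{vsize} and \eqref{scales}, we have $u\prec\varphi$ and $u\ge c\varphi/2$. Also $\cE_0\prec\delta^{1/2}\varphi$.
\item For $y\in Z$, take $m=\delta^{1/2}\varphi\Phi$. By (c) and (d), both $\psi\varphi$ and $\cE_0$ are $\prec\delta^2\varphi\le\delta^{1/2}m$. By Step 1, $u\prec m$ and $|u|+h|\nabla u|\ge cm$.
\end{itemize}
In both cases $m\le\varphi$. We obtain $W\prec\delta^{1/2}$, supported in $\{|y|\le L,\ |t|\le r/5\}$, and $\tilde u$, such that $\tilde u\prec\varphi$ on $\Omega'$ and
\[(\cL+W)\tilde u=0\qquad\text{in }\Omega\cap\{|t|<r/10\}.\]
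By \eqref{scales}, every derivative of $W$ is $O(r^{-N})$ for all $N$. In particular $|W|\le h\omega$, so that $Q+W\ge0$. We define
\[U_{k+1}=U+V^0_{k+1}+Q+W,\qquad \psi_{k+1}=\chi(10|t|/r)\,\chi(4|y|/(\theta r))\,\tilde u,\]
\[Z_{k+1}=\Omega'\setminus\{|t|<r/10,\ |y|<\theta r/4\},\]
and we let $y_{k+1}$ be the point $y=y_k$, $t=0$. Note that $V_{k+1}^0$ vanishes on $\Omega$. Property (a) holds, and so does (b), since $\tilde u=\psi\varphi+o(1)$.

On $Z_{k+1}$, either $|t|\ge r/10$, and then $\varphi\le e^{-r^\sigma/(200h)}=\delta_{k+1}^2$, or $|y|\ge\theta r/4$. In the second case $\tilde u=\delta^{1/2}v\prec e^{-\theta r/(10L)}\le\delta_{k+1}^2$, by \eqref{vsize} and \eqref{scales}. This proves (c).

\medskip\noindent{\bf Step 3: proof of (d).}
We use that the barrier $Q$ is thin in the direction of $x_1$. Join $y_{k+1}$ to a point of $Z_{k+1}$ as follows. First move $x_1$ radially until $|x_1|=3\theta r$. Then follow a path of length $O(r)$ in the connected set $\{|x_1|=3\theta r\}$. Finally move $x_1$ radially inwards.

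Since $U_{k+1}=0$ for $|x_1|\ge2\theta r$, Lemma \ref{harnack} shows that $\log\Phi_{k+1}$ changes by $O(1)$ along the middle part. On the radial parts, we use \eqref{loglip} when $|x_1|\le L+1$. For $|x_1|>L$ we have $U_{k+1}+\kappa_{k+1}^2\le r^{-\rho}$ and $f_{k+1}=0$, so
\[|\nabla\log\Phi_{k+1}|\le C_0\big(r^{-\rho/2}/h+1/(|x_1|-L)\big).\]
The total change is at most $6C_0\theta r^\sigma/h+r^{o(1)}$. We take $\theta=1/(3000\,C_0)$, assuming as we may that $C_0\ge1$, and (d) follows. The induction is complete.

\subsection{Proof of Theorem \ref{lower}.}

We carry out infinitely many stages, with parameters $\ell_j$ and $h_j$. For $k\ge2$, let $V_k$ be the sum over all stages of the functions $Q+W$ built on $\R^{3k}$. We take $\ell_j$ so large that $r_2/2$ exceeds all earlier values of $L_n$, and that $|\partial^\nu W|\le r^{-\rho-|\nu|}$ for $|\nu|\le j$ in each step. The terms of $V_k$ then have disjoint supports, on which $r_k/2\le|x_k|$ and $|(x_1,\dots,x_k)|\le2r_k$. Hence $V_k$ is smooth, nonnegative, and satisfies \eqref{decay}.

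Later stages do not change the potential on the support of the function $\psi_n$ of stage $j$. By (b) and (c), for $h=h_j$,
\[\|\br x^{-s}\psi_n\|\ge cL_n^{-s}h^{3n/2},\qquad \|\br x^s(P-1)\psi_n\|\le CL_n^{s+3n/2}\delta_n^2 .\]
On the other hand, $\|\br x^{-s}\psi_n\|\le\cN_s(\{1\};h)\,\|\br x^s(P-1-i\eta)\psi_n\|$ for all $\eta>0$. Let $\eta\to0$. If $\ell_j$ is large enough, we obtain, for all $s\le j$,
\[\cN_s(\{1\};h_j)\ge\delta_n^{-1}\ge r_{n+1}\ge\exp_n(\sigma\varepsilon_{\ell_j}\ell_j/4)\ge\exp_n(\varepsilon(h_j)/h_j).\]
The last inequality uses $1/3\le h_j\ell_j\le1$. \qed

\begin{remark}\label{three}
For $n=2$, property (d) is not needed at $k=2$, so the cutoff in $y$ can be omitted from $Q$. The example then has the form $V_1(x_1)+V_2(x_2)+W(x_1,x_2)$. By increasing the $\ell_j$, the three-body force $W$ can be taken in any given neighbourhood of $0$ in the Schwartz space.
\end{remark}

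\section{The upper bound.}\label{sec-upper}

\subsection{Main lines of the proof.}

Theorem \ref{upper} follows from a Mourre estimate with no compact remainder and with an explicit constant.

\begin{proposition}\label{mourre}
Let $P$ have height $n\ge1$. Let $\epsilon\in\,]0;1]$ be fixed and let $\Lambda\ge1$ be moderate. There is $K\le\exp_n(\M/h)$ such that, for all real $E\le\Lambda$ and all $u\in H^2$,
\begin{equation}\label{M}
\br B_u\ge(2E_+-\epsilon)\|u\|^2-K\|(P-E)u\|^2 .
\end{equation}
\end{proposition}

We argue by induction on $n$. For $X=\{0\}$ we have $P=B=0$, and \eqref{M} holds with $K=1/\epsilon$. Until the end of Subsection \ref{close}, $K\ge1$ denotes a constant for which \eqref{M} holds in all proper subsystems, for the finitely many choices of $(\epsilon,\Lambda)$ that we use. Thus $K=O(1)$ if $n=1$, and $K\le\exp_{n-1}(\M/h)$ otherwise.

We call a quantity \emph{polynomial} if it is at most $(\M K)^C$. It suffices to prove \eqref{M} for $P$ with a constant $e^{R/h}$, where $R$ is polynomial. We first treat functions which vanish in a ball of polynomial radius. A Carleman estimate across this ball then produces the new exponential.

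\subsection{The estimate at infinity.}

\begin{lemma}\label{infinity}
Let $\mu\le\Lambda$ be a bounded, real, smooth function on $\{|x|\ge1\}$, with $|x||\nabla\mu|+|x|^2|\nabla^2\mu|\le\M$. There is a polynomial $R$, depending on $\mu$ only through these two upper bounds, such that
\[\br B_v\ge\br{2\mu_+-2\epsilon}_v-4K\|(P-\mu)v\|^2\]
for all $v\in H^2$ vanishing on $\{|x|\le R\}$.
\end{lemma}

\begin{proof}
Given a unit vector $x$, let $X^a$ be the sum of the $X^b$ orthogonal to it. Then $X^a\ne X$, and $x^b\ne0$ whenever $X^b\not\subset X^a$. So there is a finite quadratic partition of unity, homogeneous of degree $0$, each member of which is supported where $|x^b|\ge c|x|$ for all $X^b\not\subset X^a$, for some proper $a$.

Let $\eta=c\epsilon/K$. Multiply this partition by the functions $\chi_*(\mu/\eta-i)$, $i\in\mathbb Z$, where $\chi_*\in C_0^\infty(]-1;1[)$ and $\sum_i\chi_*(\cdot-i)^2=1$. We get a partition $\sum J^2=1$ with bounded overlap, and
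\[|\nabla J|+|\nabla^2J|\le\M K^2/R\qquad\text{for }|x|\ge R .\]
On the support of each $J$, we have $|\mu-\mu_J|\le\eta$ for a constant $\mu_J\le\Lambda$.

Let $P_a$ and $B_a$ be obtained from $P$ and $B$ by deleting the $V_b$ with $X^b\not\subset X^a$. For large $R$, the Coulomb terms of these $V_b$ vanish on $\supp Jv$. So $P-P_a$ and $B-B_a$ are $O(R^{-\rho})$ there.

After a semiclassical Fourier transform on $(X^a)^\perp$, with dual variable $\xi$, the operators $P_a$ and $B_a$ are those of the subsystem $a$, increased by $|\xi|^2$ and $2|\xi|^2$ respectively. We apply \eqref{M} to the subsystem at energy $\mu_J-|\xi|^2$. Since $(\mu_J-|\xi|^2)_++|\xi|^2\ge(\mu_J)_+$, we get
\[\br B_{Jv}\ge\br{2\mu_+-2\eta-\epsilon-CR^{-\rho}}_{Jv}-K\|(P_a-\mu_J)Jv\|^2 .\]
Moreover,
\[\|(P_a-\mu_J)Jv\|\le\|J(P-\mu)v\|+(\eta+CR^{-\rho})\|Jv\|+\|[p^2,J]v\| .\]
We sum over $J$, using the IMS formula $B=\sum JBJ-2h^2\sum|\nabla J|^2$. The terms containing derivatives of $J$ are at most $\M K^5R^{-2}\|v\|_1^2$. By \eqref{H1}, the result follows for $c$ small and $R$ polynomially large.
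\end{proof}

\subsection{Local mass of quasimodes.}

Fix a constant $E_0\in\,]0;1]$ and a moderate $\Lambda$. In this subsection $E\in[E_0;\Lambda]$.

\begin{proposition}\label{carleman}
There are $\beta\in\,]0;1[$, with $1/\beta$ moderate, and a polynomial $R_1$, such that
\[\|\br x^{-\beta}u\|\le e^{R_1/h}\,\|\br x^{1-\beta}(P-E)u\|\]
for all compactly supported $u\in H^2$.
\end{proposition}

\begin{proof}
Let $\alpha$ be as in Lemma \ref{linear}, and let $c_0>0$ be small in terms of $E_0$. Choose a smooth nonincreasing function $\phi$ on $\R$ such that $\phi=3\alpha$ on $]-\infty;2]$, $\phi=0$ on $[C\log(2+\alpha);+\infty[$, and
\[|\phi'|\le c_0(1+\phi),\qquad |\phi''|\le C\alpha .\]
For this, let $\log(1+\phi)$ decrease to $0$ with slope at most $c_0$ in modulus. Define a radial weight $F$ by
\[F'(r)=\phi\big(\log(r/R)\big)-h\beta/r,\qquad F(5R/2)=5\alpha R/2 .\]
We shall fix $\beta$ first, and then take $R$ polynomially large.

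\emph{Exterior estimate.} Assume that $u=0$ for $|x|\le R$, and use the notation of \eqref{conj}. The function $\mu=E+F'^2$ satisfies the assumptions of Lemma \ref{infinity}, with moderate bounds independent of $R$ and $\beta$. For $|x|\ge R$,
\[|\dot\mu|\le Cc_0(1+\phi^2)+\M/R\le\mu/4,\qquad |\dot\gamma|+|\ddot\gamma|\le\M/R .\]
Also $\gamma=\gamma_0-h\beta/|x|^2$ with $0\le\gamma_0\le3\alpha/R$, and $\||x|^{-1}Av\|\le C\|v\|_1$. We combine \eqref{virial} with Lemma \ref{infinity} for $\epsilon=E_0/4$:
\[E_0\|v\|^2+\frac4h\|\gamma_0^{1/2}Av\|^2\le\frac Ch\|v\|_1\|\br xf\|+C\beta\|v\|_1^2+4K\|(P-\mu)v\|^2 .\]
By \eqref{conj},
\[\|(P-\mu)v\|^2\le C\|f\|^2+C\alpha R^{-1}\|\gamma_0^{1/2}Av\|^2+\M R^{-2}\|v\|_1^2 .\]
By \eqref{H1} and \eqref{energy}, $\|v\|_1^2\le M_0\|v\|^2+\|f\|^2$, where $M_0\ge1$ is moderate and independent of $R$ and $\beta$. We take $\beta=cE_0/M_0$ with $c$ small. For polynomially large $R$, the error terms are absorbed, and
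\begin{equation}\label{ext}
\|u\|_F\le\M\|v\|_1\le\M Kh^{-1}\|\br xe^{F/h}(P-E)u\| .
\end{equation}

\emph{Gluing.} For a general $u$, apply Lemma \ref{linear} to $\chi_1u$ and \eqref{ext} to $\chi_2u$. Here $\chi_1=1$ for $|x|\le3R$ and $\chi_1=0$ for $|x|\ge4R$, while $\chi_2=0$ for $|x|\le R$ and $\chi_2=1$ for $|x|\ge2R$. We may assume that $\br x|[P,\chi_j]u|\le C(|u|+|pu|)$. Since $F'\ge2\alpha$ on $[R;4R]$,
\[F\ge\alpha|x|+\alpha R/2\ \text{ on }\supp\nabla\chi_1,\qquad F\le\alpha|x|-\alpha R/2\ \text{ on }\supp\nabla\chi_2 .\]
So the commutator term in each estimate is at most $Ke^{\M/h}e^{-\alpha R/(2h)}$ times the left side of the other. For polynomially large $R$, both are absorbed on adding the estimates.

On the supports of $\chi_1$ and $\chi_2$ respectively, the weights $e^{\alpha|x|/h}$ and $e^{F/h}$ equal $\br x^{-\beta}$ up to factors between $e^{-\M R/h}$ and $e^{\M R/h}$. This gives the result with $R_1=\M R$.
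\end{proof}

The gain $\beta$ allows us to remove the condition on the support without losing another exponential.

\begin{corollary}\label{local}
For all $u\in H^2$, $R'\ge1$ and $\eta\in\,]0;1]$,
\[\|u\|_{L^2(|x|\le R')}\le\eta\|u\|+\big(\M e^{R_1/h}R'/\eta\big)^{\M}\,\|(P-E)u\| .\]
\end{corollary}

\begin{proof}
Apply Proposition \ref{carleman} to $\chi(|x|/L)u$, with $L\ge R'$. The left side above is then at most
\[CR'e^{R_1/h}\big(L\|(P-E)u\|+L^{-\beta}\|u\|_1\big).\]
Use \eqref{H1} and take $L=(\M e^{R_1/h}R'/\eta)^{1/\beta}$.
\end{proof}

\subsection{Proof of Proposition \ref{mourre}.}\label{close}

Let $E\le\Lambda$, $u\in H^2$ and $D=\|(P-E)u\|$. Let $R$ be polynomially large and let $m$ be a moderate integer. Among the $m$ shells $\{2^jR\le|x|\le2^{j+1}R\}$, $0\le j<m$, one contributes at most $\|u\|_1^2/m$ to $\|u\|_1^2$. Call its inner radius $R_*$.

Take $\chi_0^2+\chi_1^2=1$, where $\chi_0,\chi_1$ are fixed smooth functions of $|x|/R_*$, with $\chi_0=1$ for $|x|\le R_*$ and $\chi_0=0$ for $|x|\ge2R_*$. The IMS formula, Lemma \ref{infinity} with $\mu=E$, and \eqref{H1} give
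\[\br B_u\ge\br B_{\chi_0u}+2E_+\|\chi_1u\|^2-3\epsilon\|u\|^2-CKD^2 .\]
By the identity in \eqref{virial} with $F=0$,
\[|\br B_{\chi_0u}|\le\frac2h\|A\chi_0u\|\,\|(P-E)\chi_0u\|\le\frac ChR_*\|u\|_1D+Cm^{-1/2}\|u\|_1^2 .\]
By \eqref{H1}, we can choose $m$ so that this is at most $\epsilon\|u\|^2+\M h^{-2}R_*^2D^2$.

It remains to bound $2E_+\|\chi_0u\|^2$. If $E\le\epsilon$, it is at most $2\epsilon\|u\|^2$. Otherwise we use Corollary \ref{local} with $E_0=\epsilon$, $R'=2^mR$ and $\eta^2=\epsilon/(2\Lambda)$. This gives
\[2E_+\|\chi_0u\|^2\le2\epsilon\|u\|^2+e^{R_2/h}D^2,\]
with $R_2$ polynomial. Altogether, \eqref{M} holds with $6\epsilon$ in place of $\epsilon$ and with a constant $e^{R_3/h}$, where $R_3$ is polynomial. As $\epsilon$ is arbitrary, the induction is complete. \qed

\subsection{Proof of Theorem \ref{upper}.}

We use Mourre's differential inequality \cite{mo,pss}. We include the argument in order to check that its constants are polynomial.

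\begin{lemma}\label{lap}
Let $S$ and $\cA$ be self-adjoint, with $S$ bounded. Assume that $B_1=i[S,\cA]$ and $B_2=i[B_1,\cA]$ are bounded, with norms at most $M\ge1$, and that $B_1+M(S-\lambda)^2\ge1/M$ for some real $\lambda$. Then, for $1/2<s\le1$ and real $\eta\ne0$,
\[\|\br\cA^{-s}(S-\lambda-i\eta)^{-1}\br\cA^{-s}\|\le C_sM^{C_s}.\]
\end{lemma}

\begin{proof}
Let $t_0=cM^{-3/(s-1/2)}$ with $c$ small. We may assume that $0<\eta\le t_0$. For $0<t\le t_0$ and $f=(S-\lambda-i\eta-itB_1)w$, we have
\[t\br{B_1}_w\le|\br{w,f}|,\qquad \|(S-\lambda)w\|\le\|f\|+2Mt_0\|w\| .\]
The assumption then gives
\begin{equation}\label{quad}
\|w\|^2\le2Mt^{-1}|\br{w,f}|+CM^2\|f\|^2 .
\end{equation}
The same holds for the adjoint. So $G_t=(S-\lambda-i\eta-itB_1)^{-1}$ exists, and $\|G_t\|\le CM/t$. Moreover $\partial_tG_t=[G_t,\cA]-tG_tB_2G_t$.

Let $\|\br\cA^s\phi\|=1$ and $\phi_t=\br{t\cA}^{s-1}\phi$, so that $\|\cA\phi_t\|+\|\partial_t\phi_t\|\le Ct^{s-1}$. Set $g(t)=\br{\phi_t,G_t\phi_t}$. By \eqref{quad}, both $\|G_t\phi_t\|^2$ and $\|G_t^*\phi_t\|^2$ are at most $CM^2t^{-1}(1+|g|)$. Therefore
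\[|g'|\le CM^3t^{s-3/2}(1+|g|).\]
By Gronwall's lemma and the choice of $t_0$, $|g(0)|\le C_s(1+|g(t_0)|)\le C_sM/t_0$. We conclude by polarization.
\end{proof}

We may assume that $s\le1$. Let $\cA=A/h$ and $S=-(P+b)^{-1}$, where $b\ge1$ is moderate and $P+b\ge1$. Then $B_1=SBS$.

Dilations preserve $H^1$ and $H^2$. The operator $B$ is bounded from $H^1$ to $H^{-1}$, and $i[B,\cA]=4p^2+(x\cdot\nabla)^2V$ is bounded from $H^2$ to $H^{-2}$. For the latter, integrate by parts once in the Coulomb terms and use Hardy's inequality. Since $S$ maps $H^{-1}$ to $H^1$ and $L^2$ to $H^2$, the operators $B_1$ and $B_2=S\,i[B,\cA]\,S+2SBSBS$ are bounded. Their norms are $O(h^{-C})$. So is that of $\br\cA^sS\br x^{-s}$, by interpolation between $s=0$ and $s=1$.

Let $E_0=\min(1,\min I)$, $E\in[E_0;1+\max I]$ and $\lambda=-(E+b)^{-1}$. We apply \eqref{M} to $Su$, with $\epsilon=E_0$. We have
\[\|(P-E)Su\|=(E+b)\|(S-\lambda)u\|,\qquad \|Su\|^2\ge\tfrac12\lambda^2\|u\|^2-\|(S-\lambda)u\|^2 .\]
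So the assumptions of Lemma \ref{lap} hold with $M\le\exp_n(\M/h)$.

The case $|\Im z|\ge1$ of the theorem is trivial. If $\Re z\in I$ and $0<|\Im z|\le1$, the real part of $\zeta=-(z+b)^{-1}$ is one of the above values of $\lambda$, and
\[(P-z)^{-1}=-S+S(S-\zeta)^{-1}S .\]
Thus $\cN_s(I;h)\le Ch^{-C}M^C\le\exp_n(\M/h)$. By the definition of $\M$, this gives both statements of Theorem \ref{upper}. \qed

\section{Molecular Hamiltonians.}\label{molecules}

Consider $n$ electrons in the field of fixed nuclei with positions $s_j\in\R^3$ and charges $z_j$:
\[P=\sum_{i=1}^n\Big(-h^2\Delta_{x_i}-\sum_j\frac{z_j}{|x_i-s_j|}\Big)+\sum_{i<k}\frac1{|x_i-x_k|}.\]
For $n=1$, this is Example 1.2 of \cite{cjk}. Our assumptions hold with $\rho=1$. The subspaces $X^a$ are generated by those of the variables $x_i$ and $x_i-x_k$. Their dimensions are multiples of $3$, so the height is $n$.

\begin{corollary}
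For any positions and charges of the nuclei, any compact interval $I\subset\,]0;+\infty[$ and any $s>1/2$, we have $\cN_s(I;h)\le\exp_n(Ch^{-C})$. Moreover, for all $u\in L^2$,
\[\int_\R\big\|\br x^{-s}e^{-itP/h}\,\mathbf 1_I(P)u\big\|^2\,dt\le\exp_n(Ch^{-C})\,\|u\|^2 .\]
\end{corollary}

\begin{proof}
The first bound is Theorem \ref{upper}. By Kato's theory of smooth operators \cite[Theorems XIII.25 and XIII.30]{rs}, the integral is at most $Ch\,\cN_s(I;h)\|u\|^2$.
\end{proof}

Theorem \ref{lower} shows that the height of the tower cannot be lowered on the basis of \eqref{decay} alone. Its proof uses many-body forces which are smooth but not analytic. We do not know whether a single exponential suffices for pair potentials, or for the purely Coulombic operator above.

\end{document}
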